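# Perelman's estimates and convergence of the Kähler–Ricci flow on singular Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Perelman's uniform estimates for the normalized Kähler–Ricci flow on every log Fano pair with klt singularities. If the pair admits a Kähler–Ricci soliton, the flow converges to it modulo automorphisms from every continuous initial potential. The convergence is uniform for potentials and smooth on the regular locus. No symmetry of the initial data is assumed.

## 1. Introduction

Let $(X,D)$ be a log Fano pair of dimension $n$. Thus $X$ is normal and projective, $D$ is an effective $\mathbb Q$-divisor, $(X,D)$ is klt, and $L=-(K_X+D)$ is ample. Put $U=X_{\rm reg}\setminus\operatorname{Supp}D$ and $G=\operatorname{Aut}(X,D)$.

Fix a smooth positively curved metric on $L$. Let $\alpha$ be its curvature form and $\mu$ its adapted measure, so that $\operatorname{Ric}\mu=\alpha$ on $U$. Let $\mathcal P$ be the set of continuous $\alpha$-psh functions with $\int e^{-\varphi}d\mu=1$. Write
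$$\omega_\varphi=\alpha+i\partial\bar\partial\varphi,\qquad m_\varphi=\frac{\omega_\varphi^n}{\int\alpha^n},\qquad \nu_\varphi=e^{-\varphi}\mu .$$
When $m_\varphi=e^{u}\nu_\varphi$ with $u$ bounded, we call $u$ the Ricci potential and set
$$a(\varphi)=\int u\,d\nu_\varphi\le0 .$$
The group $G$ acts on $\mathcal P$ by $\nu_{g\cdot\varphi}=g^*\nu_\varphi$. This action preserves $a$ and the sup distance.

Every $\varphi_0\in\mathcal P$ generates a unique weak Kähler–Ricci flow $\varphi_t\in\mathcal P$ [ST, BBEGZ]. It is smooth on $U\times(0,\infty)$, where
$$\dot\varphi=u-a,\qquad \partial_t\omega=\omega-\operatorname{Ric}\omega .$$
Let $R$ denote its scalar curvature.

**Theorem A.** There is a constant $C$, depending only on the fixed data and a bound for $\|\varphi_0\|_\infty$, such that for all $t\ge1$, $x\in U$ and $0<r\le1$,
$$\sup_U\big(|u|+|\nabla u|+|R|\big)\le C,\qquad \operatorname{diam}(U,\omega_t)\le C,\qquad m_t(B_t(x,r))\ge r^{2n}/C .$$

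A *soliton* is a potential $\varphi\in\mathcal P$, smooth and Kähler on $U$, with bounded Ricci potential, for which some $\xi\in\operatorname{Lie}G$ has two properties:

- $\operatorname{Im}\xi$ generates a compact torus fixing $\varphi$;
- $u-a=\frac d{dt}\big|_{0}\exp(t\operatorname{Re}\xi)\cdot\varphi$ on $U$.

These are the singular Kähler–Ricci solitons of [BW, HL]. The case $\xi=0$ gives Kähler–Einstein metrics.

**Theorem B.** Suppose $(X,D)$ has a soliton $\varphi_*$. For every $\varphi_0\in\mathcal P$ there are $g_t\in G$ such that $g_t\cdot\varphi_t\to\varphi_*$ uniformly on $X$ and in $C^\infty_{\rm loc}(U)$. If there is no soliton, then $\inf_{g\in G}\|g\cdot\varphi_t\|_\infty\to\infty$.

**Theorem C.** On every log Fano pair and for every $\varphi_0$, the function $a(\varphi_t)$ increases to $a_*=\sup a(\psi)$. The supremum is over all $\psi\in\mathcal P$ with bounded Ricci potential.

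### Previous results

For Fano manifolds, Theorem A is due to Perelman [SeT]. Theorem B was proved by Tian–Zhu and Tian–Zhang–Zhang–Zhu [TZ1, TZ2, TZZZ] for Kähler–Einstein metrics, and for solitons with invariant initial data. Dervan–Székelyhidi [DS] removed the invariance and proved Theorem C, using the solution of the Hamilton–Tian conjecture.

Perelman's estimates extend to orbifolds. Liu–Zhang [LZ1, LZ2] proved them, with convergence to conical Kähler–Einstein metrics, for cone singularities along a smooth pluri-anticanonical divisor in a Fano manifold. Conical spheres are treated in [PSSW].

For general klt singularities, Berman–Boucksom–Eyssidieux–Guedj–Zeriahi [BBEGZ] proved weak convergence when the Mabuchi functional is proper. They described Perelman's estimates as "out of reach for the moment on singular varieties". Berman–Witt Nyström [BW] proved weak convergence to solitons in the torus-invariant setting, under a properness assumption.

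Two recent advances do not cover this problem. The Type I estimates of Jian–Song [JS] concern smooth manifolds. The RCD theorem of Guo–Song–Sturm [GSS] for klt spaces needs a lower Ricci bound, which is unavailable along the flow.

To my knowledge, Theorems A–C are new for general klt pairs, already when $D=0$. We do not address the limit of the flow when no soliton exists.

### Method

Theorem B uses the key idea of Liu–Zhang [LZ2]. In a continuous family of flows, the intermediate value theorem produces flows at a prescribed distance from the canonical metric. Monotonicity of $a$ forces their limit to be canonical, which contradicts uniqueness. Liu–Zhang vary a twisting parameter or the cone angle. We vary the initial potential, as in [TZ2].

This argument needs Theorems A and C. The obstacle to Theorem A is that positive discrepancies create unbounded negative Ricci curvature on a resolution. That curvature is small in $L^1$, a feature also exploited in [CCH]. We cancel it with a weight in a Weitzenböck formula (Lemma 4).

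## 2. Conventions and quoted results

We write $\Delta h=g^{i\bar k}h_{i\bar k}$, $\Box=\partial_t-\Delta$, and $\langle\nabla h,\nabla h'\rangle=\operatorname{Re}g^{i\bar k}h_ih'_{\bar k}$. With $|\nabla^2h|^2=|h_{ik}|^2+|h_{i\bar k}|^2$, we have
$$\big|\nabla|\nabla h|^2\big|^2\le2|\nabla h|^2|\nabla^2h|^2. \tag{1}$$
Unmarked integrals use the normalized volume measure of the metric in question, and $\iint$ includes integration in time. Fix $K\ge\|\varphi_0\|_\infty$.

Take a log resolution $Y\to X$, obtained by blow-ups over $X\setminus U$, and a Kähler form $\omega_Y$. On $Y$,
$$\mu=\prod|s_i|^{2c_i}\,\Omega_Y,\qquad c_i>-1,$$
where $\Omega_Y$ is a smooth volume form, $s_i$ defines a divisor $E_i$, and $|s_i|\le1$. Since $D\ge0$, the divisor $E_i$ is exceptional whenever $c_i>0$. For $\varepsilon=\varepsilon_j\downarrow0$, put
$$\alpha_j=\alpha+\varepsilon\omega_Y,\qquad \mu_j=\prod(|s_i|^2+\varepsilon)^{c_i}\Omega_Y .$$
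The densities of $\mu_j$ are bounded in $L^p(\Omega_Y)$ for some $p>1$.

**(Q1) Construction of the flow** [ST, BG, GLZ, BBEGZ]. Approximate $\varphi_0$ uniformly by smooth strictly $\alpha_j$-psh functions. Solve on $Y$
$$\frac{\omega_j^n}{\int\alpha_j^n}=e^{\partial_t\hat\varphi_j-\hat\varphi_j}\mu_j,\qquad \omega_j=\alpha_j+i\partial\bar\partial\hat\varphi_j .$$
On each compact interval $I\subset(0,\infty)$, the functions $\hat\varphi_j$ and $v_j=\partial_t\hat\varphi_j$ are uniformly bounded on $Y$ and bounded in $C^\infty_{\rm loc}(U\times I)$. The bounds depend on $\varphi_0$ only through $K$.

The $\hat\varphi_j$ converge locally smoothly to a solution $\hat\varphi$, with continuous time slices on $X$. The flow is $\varphi_t=\hat\varphi_t+\log\int e^{-\hat\varphi_t}d\mu$. By uniqueness, it is a semigroup commuting with $G$. Two solutions satisfy $\|\hat\varphi_t-\hat\varphi'_t\|_\infty\le e^t\|\varphi_0-\varphi'_0\|_\infty$.

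**(Q2) Monge–Ampère estimates** [EGZ, DP]. An $L^r$ bound, $r>1$, on the Monge–Ampère density of a bounded $\alpha_j$-psh function bounds its oscillation independently of $j$. A uniformly bounded family of $\alpha$-psh functions with such a density bound is relatively compact in the sup norm.

**(Q3) Geodesics** [Be, BBEGZ, Da]. Two bounded $\alpha$-psh functions are joined by a geodesic, which is convex and uniformly Lipschitz in time and monotone in its endpoints. Along it, the Monge–Ampère energy $E$ is affine and $\Lambda(\varphi)=-\log\int e^{-\varphi}d\mu$ is convex. Also
$$E(\varphi')-E(\varphi)\le\int(\varphi'-\varphi)\,dm_\varphi .$$
Let $\varphi\wedge\varphi'$ be the largest $\alpha$-psh function below both. Then $d_1=E(\varphi)+E(\varphi')-2E(\varphi\wedge\varphi')$ is a metric.

**(Q4) Uniqueness.** Any two solitons lie in the same $G$-orbit.

For $D=0$ this is [BW, Theorem 1.4]. We recall why the same argument applies to pairs. A soliton minimizes the weighted Ding functional $\Lambda-E_\xi$ on invariant potentials, and $E_\xi$ is affine along geodesics [BW, HL]. Conjugate the two soliton fields into one maximal torus. Along its orbits the Ding functionals are affine and bounded below. Hence both fields are critical points of the strictly convex Laplace transform of the Duistermaat–Heckman measure, so they coincide.

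It follows that $\Lambda$ is affine along the geodesic between the two solitons. The equality case of Berndtsson's theorem [BBEGZ, Appendix C] gives an automorphism of $X$ relating their Kähler currents. It preserves $D$, since both volume measures are comparable to $\mu$.

**Evolution equations.** Put $v=\partial_t\hat\varphi$ and $B=\partial\bar\partial v$. Then $u-v$ depends only on time. On both the approximate and the limit flows,
$$\partial_tg=B,\qquad \partial_tm=(\Delta v)m,\qquad \Box v=v,\qquad \Box\Delta v=\Delta v-|B|^2. \tag{2}$$
Since $|B|^2\ge(\Delta v)^2/n$, the maximum principle on $Y$ gives
$$\Delta v\le n/(1-e^{-t}) \tag{3}$$
for the approximate flows, hence for the limit. On the limit flow we also have
$$R=n-\Delta v,\qquad \Box u=u-a,\qquad \Box|\nabla v|^2=|\nabla v|^2-|\nabla^2v|^2. \tag{4}$$

## 3. Estimates on the resolution

In Sections 3 and 4, fix $I=[t_0,t_1]\subset(0,\infty)$. Constants may depend on $K$ and, locally uniformly, on $t_0<t_1$. They do not depend on $j$, which we often omit.

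**Lemma 1.** There are smooth functions $V_j\ge0$ such that
$$\operatorname{Ric}\omega_j\ge-(V_j+|B_j|)\,\omega_j,\qquad \sup_{t\in I}\int V_j\to0 .$$

*Proof.* Let $\Theta_i$ be the curvature of the metric on $\mathcal O(E_i)$. Put
$$\beta_i=\Theta_i+i\partial\bar\partial\log(|s_i|^2+\varepsilon),\qquad \kappa=\sum_i\frac{\varepsilon}{|s_i|^2+\varepsilon}.$$
Direct differentiation gives $\beta_i\ge-C\kappa\omega_Y$ and
$$\operatorname{Ric}\omega_j=\omega_j-i\partial\bar\partial v_j-\varepsilon\omega_Y-\sum c_i\beta_i .$$
Let $V_j$ be the $\omega_j$-trace of $\varepsilon\omega_Y+\sum_{c_i>0}c_i\beta_i+C\kappa\omega_Y$. For large $C$ this form is semipositive and the Ricci inequality holds.

If $c_i>0$, then $E_i$ is exceptional, so
$$\int\beta_i\wedge\omega_j^{n-1}=2\pi\int_{E_i}\alpha_j^{n-1}=O(\varepsilon).$$
The potentials are bounded, so the Chern–Levine–Nirenberg inequality gives $\int(-\log|s_i|^2)\,\omega_Y\wedge\omega_j^{n-1}\le C$. Finally,
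$$\frac{\varepsilon}{|s_i|^2+\varepsilon}\le\sqrt\varepsilon+\frac{2\log|s_i|^2}{\log\varepsilon},$$
so the contribution of $\kappa$ also tends to zero. ∎

The next inequality is known [GPSS, GT]. We include a short proof.

**Lemma 2.** For some $\gamma>1$, we have $\|h\|_{2\gamma}^2\le C\int(|\nabla h|^2+h^2)$ on $(Y,\omega_j(t))$ for $t\in I$.

*Proof.* Put $r=(p+1)/2$ and $q=2nr$. Let $F\ge0$ be smooth with $\|F\|_q\le1$. By Yau's theorem, solve
$$(\omega_j+i\partial\bar\partial\psi)^n=c^{-1}(1+F^n)\omega_j^n,\qquad 1\le c\le2 .$$
By Cauchy–Schwarz, the density on the right is bounded in $L^r(\Omega_Y)$. So $\operatorname{osc}\psi\le C$ by (Q2).

The function $y=1+\sup\psi-\psi$ lies in $[1,C]$. The arithmetic–geometric mean inequality gives $-\Delta y\ge F/2-n$. Integration by parts gives $\int(-\Delta y/y)h^2\le\int|\nabla h|^2$. Hence $\int Fh^2\le C\int(|\nabla h|^2+h^2)$. Take the supremum over $F$. ∎

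Let $w_1\ge0$ belong to $C_c^\infty(U)+\mathbb R$, with $\int w_1\,dm_{t_1}=1$. Solve the conjugate heat equation on $Y\times I$:
$$\partial_tw_j+\Delta w_j+(\Delta v_j)w_j=0,\qquad w_j(t_1)=w_1. \tag{5}$$

**Lemma 3.** The following bounds hold.

1. $\iint(\Delta v_j)^2\le C$.
2. $0\le w_j\le C\|w_1\|_\infty$, and $\|w_j(t)\|_2\le C$ for $t\le(t_0+t_1)/2$. Here $C$ is independent of $w_1$.
3. $\sup_I\int|\nabla w_j|^2+\iint(\Delta w_j)^2\le C(w_1)$.

*Proof.* The tensor $N=(\Delta v)g-B$ is divergence free, and
$$\partial_t(|\nabla h|^2m)=\big(2\langle\nabla h,\nabla\dot h\rangle+N(\nabla h,\nabla h)\big)m .$$
On $Y$ we also have $\int|\partial\bar\partial h|^2=\int(\Delta h)^2$.

(1) Let $J=\int e^{-v}|\nabla v|^2=\int e^{-v}\Delta v$. By (3), $0\le J\le C$ and $\dot v=\Delta v+v\le C$. Integrating by parts,
$$J'=\int e^{-v}\big(\dot v|\nabla v|^2-2\dot v\Delta v+(\Delta v)^2-|B|^2\big)\le C-\tfrac12\int e^{-v}(\Delta v)^2 .$$
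Now integrate in time.

(2) The pointwise bounds follow from (3) and the maximum principle. The mass of $w_j$ is constant in time and tends to $1$. In backward time, $y=\|w_j\|_2^2$ satisfies
$$y'\le-2\|\nabla w_j\|_2^2+Cy\le-c\,y^{1+\theta}+Cy$$
for some $\theta>0$, by Lemma 2 and Hölder's inequality. This bounds $y$ after any definite time, independently of its initial value.

(3) Integration by parts gives
$$\frac d{dt}\int|\nabla w|^2=2\int(\Delta w+w\Delta v)\Delta w-\int w\langle N,\partial\bar\partial w\rangle\ge\|\Delta w\|_2^2-4\|w\|_\infty^2\|\Delta v\|_2^2 .$$
Integrate and use (1). ∎

By local parabolic estimates, a subsequence of $w_j$ converges in $C^\infty_{\rm loc}(U\times I)$ to a solution $w$ of (5) on the limit flow. It satisfies the same bounds.

**Lemma 4.** Let $h_j$ be smooth and uniformly bounded on $Y\times I$, with $\iint(\Delta h_j)^2\le C$. Suppose $h_j\to h$ locally smoothly on $U\times I$. Then
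$$\iint_{U\times I}\big(|\nabla^2h|^2+|\nabla h|^4\big)\le C'.$$
In particular, this holds for $h=v$ and $h=w$.

*Proof.* Fix $j$ and $t$, and write $h$ for $h_j$. Solve $\Delta\psi-\psi=V_j$ on $Y$. Then $\psi\le0$ and $\int|\psi|=\int V_j$. The function $\chi=e^{\psi/2}\le1$ satisfies
$$\Delta\chi^2\ge4|\nabla\chi|^2-|\psi|e^\psi. \tag{6}$$
Integrating (6) and using $(1-\chi)^2\le|\psi|$, we get
$$\int\big(|\nabla\chi|^2+(1-\chi)^2\big)\le2\int V_j\to0. \tag{7}$$

For a smooth section $\sigma$ of a Hermitian holomorphic bundle with mean curvature $\mathcal K$, the Weitzenböck formula is
$$\|\nabla^{1,0}\sigma\|_2^2=\|\bar\partial\sigma\|_2^2+\int\langle\mathcal K\sigma,\sigma\rangle .$$
Apply it to $\sigma=\partial h$, with the metric on the cotangent bundle multiplied by $e^\psi$. Then
$$\mathcal K=-\operatorname{Ric}-\Delta\psi\le|B|+|\psi|,$$
so the term $V_j$ has cancelled. Put $A_{ik}=\chi(h_{ik}+h_i\psi_k)$ and $z=\chi|\nabla h|$. Since $|\psi|e^\psi\le1$,
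$$\|A\|_2^2\le\|\Delta h\|_2^2+\|B\|_2\|z^2\|_2+\|\nabla h\|_2^2. \tag{8}$$

Kato's inequality gives $|\nabla z|\le|A|+|\partial\bar\partial h|$. Multiplying (6) by $z^2$ and integrating by parts gives
$$\int z^2|\nabla\chi|^2\le\int(|\nabla z|^2+z^2).$$
Next,
$$\int z^4=\int z^2\chi^2\langle\nabla h,\nabla h\rangle\le\|h\|_\infty\int z^2\big(|\Delta h|+2|\nabla z|+2z|\nabla\chi|\big).$$
Also $\|\nabla h\|_2^2\le\|h\|_\infty\|\Delta h\|_2$. Together these give
$$\|z^2\|_2\le C(1+\|\Delta h\|_2+\|A\|_2).$$
Insert this in (8) and use $\|B\|_2=\|\Delta v\|_2$:
$$\int(|A|^2+z^4)\le C\big(1+\|\Delta h\|_2^2+\|\Delta v\|_2^2\big).$$

Integrate over $I$ and let $j\to\infty$. By (7), along a subsequence $\chi\to1$ and $\nabla\chi\to0$ almost everywhere on $U\times I$. Since $A_{ik}=\chi h_{ik}+2h_i\chi_k$, Fatou's lemma bounds $\iint(|h_{ik}|^2+|\nabla h|^4)$ in the limit. The mixed derivatives are controlled by $\|\partial\bar\partial h_j\|_2=\|\Delta h_j\|_2$. ∎

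## 4. Bounds on finite time intervals

From now on we work on $U$ with the limit flow.

### Cutoffs and a maximum principle

Choose sections $\sigma_i$ of a multiple $\ell L$ whose common zero set is $X\setminus U$. Put
$$\rho=\ell^{-1}\log\sum|\sigma_i|^2-\hat\varphi-C\le-1,\qquad b=\log(-\rho).$$
Then $\rho\to-\infty$ at $X\setminus U$, and
$$\Delta\rho\ge-n,\qquad |\dot\rho|\le C,\qquad \Delta b\le n-|\nabla b|^2 .$$
Let $\eta_k=\zeta(-\rho/k)$, where $\zeta$ is smooth, nonincreasing, equal to $1$ on $(-\infty,1]$ and zero on $[2,\infty)$. These functions have compact support in $U$ and increase to $1$. They satisfy
$$\|\dot\eta_k\|_\infty+\int\big(|\nabla\eta_k|^2+|\Delta\eta_k|\big)\le C/k. \tag{9}$$

To see this, choose a smooth convex $\Phi$ vanishing on $(-\infty,-3]$, with $\Phi',\Phi''\ge1$ on $[-2,-1]$. The identity $\int\Delta\Phi(\rho/k)=0$ gives
$$\int_{\{k\le-\rho\le2k\}}\big(k^{-2}|\nabla\rho|^2+k^{-1}(\Delta\rho+n)\big)\le C/k,$$
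and (9) follows. We record three tools.

**(a) Integration by parts.** By (9), $\int\operatorname{div}Z=0$ if $Z\in L^2$ and $\operatorname{div}Z\in L^1$. If $h$ is bounded and $\Delta h$ is bounded on one side, then $\Delta h\in L^1$ and $\int\Delta h=0$. Lemma 2 passes to the limit for compactly supported functions, and then extends to bounded functions with gradient in $L^2$.

**(b) Hardy's inequality.** If $h,\nabla h\in L^2(U\times I)$, then $\iint h^2|\nabla\eta_k|^2\to0$.

Indeed, testing $\Delta b\le n-|\nabla b|^2$ against $h^2$ gives
$$\int h^2|\nabla b|^2\le2n\int h^2+4\int|\nabla h|^2$$
for compactly supported $h$. This extends to bounded $h$ by (9), and to all $h$ by truncation. Now use $|\nabla\eta_k|\le C|\nabla b|\,1_{\{-\rho\ge k\}}$.

**(c) Maximum principle.** Let $H$ be bounded on $U\times I$, $C^2$ in space and $C^1$ in time, with $\sup H>\sup H(t_0)$. For each constant $A$ there is a sequence of points along which
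$$H\to\sup H,\qquad \liminf(\Box H-A|\nabla H|)\ge0 .$$
Take maximum points of $H-\delta b$ as $\delta\downarrow0$. At these points $\nabla H=\delta\nabla b$ and $\Box H\ge\delta(|\nabla b|^2-C)$.

### Gradient and scalar curvature

**Lemma 5.** Let $q\ge0$ be smooth, with $q,\nabla q\in L^2(U\times I)$. Suppose $\Box q\le q+e$, where $0\le e\in L^1(U\times I)$. For every nonnegative $w_1\in C_c^\infty(U)$ of mass one,
$$\int q(t_1)w_1\le C\|q\|_{L^2(U\times I)}+C\|w_1\|_\infty\iint e .$$

*Proof.* With $w$ as in Section 3,
$$\frac d{dt}\int\eta_kqw=\int\eta_kw\,\Box q+\int\dot\eta_kqw+\int\langle\nabla\eta_k,q\nabla w-w\nabla q\rangle .$$
The last two terms tend to zero in $L^1(I)$, by (9), (b) and Lemma 3. Gronwall's inequality gives, for almost every $t$,
$$\int q(t_1)w_1\le C\int q(t)w(t)+C\|w\|_\infty\iint e .$$
Average over the first half of $I$ and use Lemma 3(2). ∎

**Proposition 6.** On $U\times I$ we have $|\nabla v|+|\Delta v|\le C$.

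*Proof.* Let $q=(1+|\nabla v|^2)^{1/2}$. By (1) and (4), $\Box q\le q$. By Lemma 4, $q$ and $\nabla q$ are bounded in $L^2$. Letting $w_1$ concentrate at a point in Lemma 5 gives $q(t_1)\le C$. The interval was arbitrary, so $|\nabla v|$ is bounded on every compact time interval.

Since $N$ is divergence free and $|N||\nabla v|\in L^2$, (a) now gives
$$\iint|B|^2=\iint(\Delta v)^2. \tag{10}$$
By (3), choose $A>0$ with $S=A-\Delta v\ge0$. By (a), $\int\Delta v=0$ and $\int S=A$ at every time. Put
$$T_M(S)=\frac{MS}{M+S},\qquad e_M=-T_M''(S)|\nabla S|^2\ge0 .$$
By (2),
$$\Box T_M(S)=T_M'(S)(|B|^2-\Delta v)+e_M .$$
The function $T_M(S)$ is bounded. Integrating against $\eta_k$ and using (9), we obtain
$$\iint e_M=\Big[\int T_M(S)\Big]_{t_0}^{t_1}-\iint\Big(T_M'(S)(|B|^2-\Delta v)+T_M(S)\Delta v\Big).$$
As $M\to\infty$, the right side tends to $\iint((\Delta v)^2-|B|^2)=0$, by dominated convergence and (10).

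Set $q_M=T_M(S)+|\nabla v|^2$. Its $L^2$ norm is bounded independently of $M$. Its gradient is in $L^2$, since $|\nabla T_M(S)|^2\le Me_M$. The inequalities $0\le T'_M\le1$ and $ST_M'\le T_M$, with (4), give $\Box q_M\le q_M+e_M$.

Apply Lemma 5 and let $M\to\infty$ with $w_1$ fixed. This gives $\int S(t_1)w_1\le C$, with $C$ independent of $w_1$. Hence $S(t_1)\le C$. Again the interval was arbitrary. ∎

## 5. Two monotone quantities

**Lemma 7.** The function $a(t)=a(\varphi_t)$ satisfies
$$a'=\int|\nabla u|^2d\nu-\int(u-a)^2d\nu\ge0 .$$
If $a$ is constant on an open time interval, then $\varphi_t$ is a soliton there.

*Proof.* The formula follows from (4), (a) and $\partial_t\nu=-(u-a)\nu$. Proposition 6 justifies differentiating under the integral.

Let $h$ be smooth, real and bounded on $U$, with $\nabla h\in L^2$. On an affine open subset of $U$, view $\nu$ as a metric on $-K_X$ with curvature $\omega$. Hörmander's theorem gives $h'$ with $\bar\partial h'=\bar\partial h$ and $\int|h'|^2d\nu\le\int|\nabla h|^2d\nu$.

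Since $D\ge0$, the measure $\nu$ locally dominates a smooth volume form on $X_{\rm reg}$. So the $L^2$ holomorphic function $h-h'$ extends to $X_{\rm reg}$, and by normality it is constant. Thus
$$\operatorname{Var}_\nu(h)\le\int|\nabla h|^2d\nu, \tag{11}$$
which proves $a'\ge0$.

Suppose $a'=0$ on an interval. Then $u$ gives equality in (11). Compactly supported variations yield
$$-\Delta u+|\nabla u|^2=u-a .$$
Applying $\Box$ and using (2) and (4) gives $u_{ik}=0$. Hence $\xi=\nabla^{1,0}u$ is holomorphic on $U$. It has bounded length, and $\mathcal L_\xi\nu=(a-u)\nu$.

Take $\ell L$ very ample. On $U$ we have $L=-K_X$, so $\sigma\in H^0(X,\ell L)$ has a holomorphic Lie derivative
$$\mathcal L_\xi\sigma=\nabla_\xi\sigma+\ell(u-a)\sigma .$$
It lies in $L^2$, by (a) and $\Delta|\sigma|^2=|\nabla\sigma|^2-n\ell|\sigma|^2$. As above, it extends to $X$.

Thus $\mathcal L_\xi$ is an endomorphism of $H^0(X,\ell L)$, and $\xi$ generates automorphisms of $(X,\ell L)$. They fix the rational section of $\ell(L+K_X)$ that trivializes it on $U$, so they preserve $D$.

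Finally, $a-u$ is real. Therefore $\operatorname{Im}\xi$ preserves $\nu$, and $\operatorname{Re}\xi$ moves $\varphi$ with velocity $u-a$. The flow of $\operatorname{Im}\xi$ is unitary on $H^0(X,\ell L)$, so it generates a compact torus. ∎

We next justify Perelman's entropy argument [P] on the incomplete manifold $U$.

**Proposition 8.** There is $C=C(K)$ such that, for $t\ge1$ and $0<\tau\le1$,
$$\int h^2\log h^2\le\tau\int(4|\nabla h|^2+Rh^2)-n\log\tau+C \tag{12}$$
for every bounded locally Lipschitz $h$ with $\nabla h\in L^2$ and $\int h^2=1$.

*Proof.* Take $I=[1/2,t_1]$ with $t_1\ge1$, and terminal data $w_1$ with $\inf w_1>0$. Since $\Delta v$ is bounded, the backward maximum principle with barrier $-\delta\rho$ shows that $\inf w>0$. So $f=-\log w$ is bounded. Lemma 4 gives $\nabla^2f\in L^2$ and $\nabla f\in L^4$ on $U\times I$.

Put
$$P=2\Delta f-|\nabla f|^2-\Delta v+f,\qquad \Gamma=|f_{ik}|^2+|(f-v)_{i\bar k}|^2 .$$
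We have $\dot f=-\Delta f+|\nabla f|^2+\Delta v$. With (2) and Bochner's formula, this gives $(\partial_t+\Delta)P=\Gamma+2\langle\nabla f,\nabla P\rangle$. Equivalently, we have Perelman's pointwise identity
$$(\partial_t+\Delta+\Delta v)(Pw)=\Gamma w .$$

Let $P_0=|\nabla f|^2-\langle\nabla v,\nabla f\rangle+f$. For a compactly supported $\eta$,
$$\int\eta P_0w=\int\eta Pw+\int w\langle\nabla\eta,\nabla(2f-v)\rangle .$$
Differentiate this with $\eta$ fixed. The first term on the right gives
$$\int\eta\Gamma w+\int\langle\nabla\eta,w\nabla P+P\nabla w\rangle .$$
In the second, use $\partial_t(2f-v)=-P+|\nabla f|^2+f-v$. The terms containing $\nabla P$ cancel. For the cutoffs $\eta_k$ we therefore get
$$\begin{aligned}\Big|\frac d{dt}\int\eta_kP_0w-\int\eta_k\Gamma w\Big|\le{}&\frac Ck\int|P_0|\\&+C\int|\nabla\eta_k|(1+|\nabla f|)\big(1+|\nabla f|^2+|\nabla^2f|+|B|\big).\end{aligned}$$
By (b), applied to $1+|\nabla f|$, the right side tends to zero in $L^1(I)$.

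Define $\mathcal F=\int(|\nabla f|^2+R)w$ and $\mathcal N=\int fw$. By (a), $\int P_0w=\mathcal F-n+\mathcal N$. Both functions are absolutely continuous, and almost everywhere
$$\mathcal N'=n-\mathcal F,\qquad (\mathcal F+\mathcal N)'=\int\Gamma w\ge\frac1n\Big(\int w\,\Delta(f-v)\Big)^2=\frac{(\mathcal F-n)^2}n .$$
Let $\tau'=\tau-1$, with $\tau(t_1)\in(0,1]$ prescribed. Then $W=\tau\mathcal F+\mathcal N-n\log\tau$ satisfies
$$W'\ge\frac\tau n\Big(\mathcal F-\frac n\tau\Big)^2\ge0 .$$

At time $1/2$ we have $1-e^{-1/2}\le\tau\le1$ and $\mathcal F\ge4\|\nabla\sqrt w\|_2^2-C$. Jensen's inequality and Lemma 2 give
$$-\mathcal N\le C+C\log(1+\|\nabla\sqrt w\|_2^2).$$
Hence $W(t_1)\ge W(1/2)\ge-C$, with $C$ independent of $t_1$, $\tau$ and $w_1$.

For $h\in C_c^\infty(U)$, take $w_1=(h^2+\delta)/(1+\delta)$ and let $\delta\to0$. The general case follows from (9) and local smoothing. ∎

## 6. Proof of Theorem A

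In this section $t\ge1$, and constants are independent of time.

**Step 1: a lower bound for $u$.** Lemma 7 gives $-C\le a\le0$. By (3) and (4), $\dot u\le u+C_0$.

Suppose $u+C_0<0$ at some point and time. Then $u+C_0\le-ce^t$ on a fixed open set at all later times. Since $\dot\varphi=u-a$, the potential tends uniformly to $-\infty$ there. This contradicts $\int e^{-\varphi}d\mu=1$. Thus $u\ge-C_0$.

**Step 2: derivative bounds in terms of $u$.** We follow Perelman [SeT]. Choose $A$ with $y=u+A\ge1$ and $A+a\ge0$. For $H=|\nabla u|^2/y$, (4) gives
$$y\Box H=2\langle\nabla u,\nabla H\rangle-|\nabla^2u|^2+(A+a)H .$$
Insert $\nabla|\nabla u|^2=y\nabla H+H\nabla u$ in (1). Where $H>0$, this gives $|\nabla^2u|^2\ge H^2/2+\langle\nabla u,\nabla H\rangle$. Hence
$$y\Box H\le\langle\nabla u,\nabla H\rangle-H^2/2+AH .$$
By Proposition 6, (c) applies on each interval $[1,T]$. We obtain $H\le\max(2A,\sup H(1))\le C$.

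For $Q=(2|\nabla u|^2-\Delta u)/y$, equations (2) and (4) give
$$y\Box Q\le2\langle\nabla u,\nabla Q\rangle+(A+a)Q-(Q-2H)^2/n .$$
Applying (c) again, we conclude that
$$|\nabla u|^2\le Cy,\qquad -\Delta u\le Cy. \tag{13}$$

**Step 3: noncollapsing of slabs.** Let $s$ be locally Lipschitz on $U$, with $|\nabla s|+|\langle\nabla s,\nabla u\rangle|\le A_1$. We claim that
$$m\{|s-s(x)|<r\}\ge c(A_1)\,r^{2n}\qquad(x\in U,\ 0<r\le1). \tag{14}$$

In (12), let $M=m\{h\ne0\}$. Jensen's inequality gives $\int h^2\log h^2\ge-\log M$. If $M$ is small enough, choose $\tau^n=e^{C+1}M$. By homogeneity,
$$\int h^2\le CM^{1/n}\int(4|\nabla h|^2+Rh^2).$$
By (a), $\int Rh^2=\int\big(nh^2+2h\langle\nabla h,\nabla u\rangle\big)$.

Put $r_k=r(1+2^{-k})/2$ and $M_k=m\{|s-s(x)|<r_k\}$. Take $h$ to be the piecewise linear function of $s$ that equals $1$ on the slab of radius $r_{k+1}$ and vanishes outside the slab of radius $r_k$. If $M_0$ is small, we get
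$$M_{k+1}\le C4^kr^{-2}M_k^{1+1/n}.$$
If $M_0/r^{2n}$ were below a fixed small constant, iteration would give $M_k\to0$. This is impossible, because every slab contains a fixed neighbourhood of $x$. This proves (14).

Since $U$ is connected, the range of $s$ is an interval. Counting disjoint slabs gives $\operatorname{osc}s\le C(A_1)$.

**Step 4: conclusion.** By (13), Step 3 applies to $s=\log y$. Since $\int e^{-u}dm=1$, we have $\inf u\le0$. Hence $u\le C$. Now (13) and (3) bound $|\nabla u|$ and $|R|$.

Step 3 then applies to $s=d_t(x,\cdot)$. It gives the diameter and volume bounds. ∎

## 7. Proof of Theorem C

We combine Berndtsson's convexity, used for this functional by He [He], with a least-action property of geodesics in the spirit of Darvas and Lempert [Da, Le].

Define
$$d(\varphi,\varphi')=E(\varphi)-E(\varphi\wedge\varphi')=\tfrac12\big(d_1(\varphi,\varphi')+E(\varphi)-E(\varphi')\big).$$
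By (Q3), $d$ satisfies the triangle inequality. Passing through $\max(\varphi,\varphi')$ gives
$$d(\varphi,\varphi')\le E(\max(\varphi,\varphi'))-E(\varphi')\le\int(\varphi-\varphi')_+\,dm_{\varphi'}. \tag{15}$$

Let $\psi\in\mathcal P$ have bounded Ricci potential $u_\psi$. Fix $T>1$. Let $(\psi_s)_{0\le s\le T}$ be the geodesic from $\psi$ to $\varphi_T$, with initial velocity $h$. The convex function $\Lambda(\psi_s)$ vanishes at both endpoints, so $\int h\,d\nu_\psi\le0$. By Jensen's inequality,
$$\int e^{-h}dm_\psi=\int e^{u_\psi-h}d\nu_\psi\ge e^{a(\psi)}. \tag{16}$$

For $\lambda\in\mathbb R$, let $\psi_s^\lambda$ be the geodesic from $\psi$ to $\psi\wedge(\varphi_T-\lambda T)$. It lies below both $\psi$ and $\psi_s-\lambda s$. By (Q3),
$$\frac sT\,d(\psi,\varphi_T-\lambda T)=E(\psi)-E(\psi^\lambda_s)\ge\int(\psi-\psi_s+\lambda s)_+\,dm_\psi .$$
Divide by $s$ and let $s\to0$.

To bound $d$ from above, apply (15) from $\psi$ to $\varphi_1-\lambda$, and then along finer and finer partitions of the path $\varphi_t-\lambda t$. The Riemann sums converge, since $\dot\varphi$ and $m_t/\mu$ are bounded on $[1,T]$. We obtain
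$$T\int(\lambda-h)_+dm_\psi\le\int(\lambda+\psi-\varphi_1)_+dm_1+\int_1^T\!\!\int(\lambda-\dot\varphi)_+dm_t\,dt .$$

Integrate against $e^{-\lambda}d\lambda$, using $\int_{\mathbb R}(\lambda-x)_+e^{-\lambda}d\lambda=e^{-x}$. Since $\int e^{-\dot\varphi}dm_t=e^{a(t)}$, (16) gives
$$Te^{a(\psi)}\le\int e^{\psi-\varphi_1}dm_1+\int_1^Te^{a(t)}dt .$$
Divide by $T$ and let $T\to\infty$. Thus $a(\psi)\le\lim a(t)$. Each $\varphi_t$ with $t>0$ is itself admissible in the supremum, so $\lim a(t)=a_*$. ∎

## 8. Proof of Theorem B

**Lemma 9.** Let $\varphi^i_t$ be flows with uniformly bounded initial data. Let $t_i\to\infty$ and $g_i\in G$. Suppose that $g_i\cdot\varphi^i_{t_i}$ is uniformly bounded and $a(\varphi^i_{t_i-1})\to a_*$. Then a subsequence of $g_i\cdot\varphi^i_{t_i}$ converges to a soliton, uniformly on $X$ and in $C^\infty_{\rm loc}(U)$.

*Proof.* Consider the flows $\psi^i_r=g_i\cdot\varphi^i_{t_i-1+r}$. Theorem A bounds $|\dot\varphi^i|$, so their initial data $\psi^i_0$ are uniformly bounded.

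By (Q1) and (Q2), a subsequence of $\psi^i_{1/2}$ converges uniformly to an element of $\mathcal P$. Let $\psi_r$, $r\ge1/2$, be the flow from this limit. By (Q1), $\psi^i_r\to\psi_r$ uniformly and locally smoothly for each $r>1/2$.

The Ricci potentials are uniformly bounded, so $a(\psi^i_r)\to a(\psi_r)$ by dominated convergence. Since $a(\psi^i_0)\le a(\psi^i_r)\le a_*$, we get $a(\psi_r)=a_*$ for all $r>1/2$. By Lemma 7, $\psi_1$ is a soliton. ∎

Suppose $\varphi_*$ is a soliton. For $s\in[0,1]$, let $\varphi^s_t$ be the flow from $(1-s)\varphi_*+s\varphi_0$, normalized to lie in $\mathcal P$. These initial data are uniformly bounded.

For fixed $t\ge1$, the function $s\mapsto a(\varphi^s_t)$ is continuous, by (Q1) and dominated convergence. By Theorem C, it increases to the constant $a_*$ as $t\to\infty$. Dini's theorem makes this convergence uniform in $s$.

We now apply the Liu–Zhang argument to
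$$\delta(s,t)=\inf_{g\in G}\|g\cdot\varphi^s_t-\varphi_*\|_\infty .$$
This function is continuous in $s$. Also $\delta(0,t)=0$, because the flow from a soliton stays in its $G$-orbit.

Fix $\epsilon>0$. We claim that for all large $t$, no $s$ satisfies $\delta(s,t)=\epsilon$. Otherwise $\delta(s_i,t_i)=\epsilon$ along a sequence with $t_i\to\infty$. Choose $g_i$ with $\|g_i\cdot\varphi^{s_i}_{t_i}-\varphi_*\|_\infty\le2\epsilon$. By Lemma 9, a subsequence converges uniformly to a soliton. By (Q4), that soliton lies in $G\cdot\varphi_*$. Hence $\delta(s_i,t_i)\to0$ along the subsequence, a contradiction.

The intermediate value theorem now gives $\delta(1,t)<\epsilon$ for all large $t$. So there are $g_t\in G$ with $g_t\cdot\varphi_t\to\varphi_*$ uniformly. Lemma 9 upgrades this to convergence in $C^\infty_{\rm loc}(U)$.

Finally, if $\inf_g\|g\cdot\varphi_t\|_\infty$ stays bounded along some sequence $t_i\to\infty$, then Theorem C and Lemma 9 produce a soliton. This proves the last assertion. ∎
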